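\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newcommand{\ic}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\mathbf{h}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{result}[theorem]{Meta-theorem}

\begin{document}

\title[Nekhoroshev-type lifespans on compact manifolds]{Nekhoroshev-type lifespans for Hamiltonian PDEs on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Nekhoroshev-type bounds on the lifespan of small solutions to semilinear Hamiltonian PDEs under a weak non-resonance condition. For Klein--Gordon equations on any compact analytic or Gevrey manifold and almost every mass, all Gevrey data of size $\eps$ stay of size $\eps$ in Sobolev norms up to times $\exp(c|\log\eps|^{3/2}/\sqrt{\log|\log\eps|})$. On any smooth compact manifold, there are open sets of data, asymptotically dense as $\eps\to0$, with lifespan at least $\exp(c\eps^{-\kappa})$. The abstract theorems behind these results require no multilinear estimates. They also apply to Schr\"odinger equations near ground states or with a random spectral multiplier. In the latter case we reach the time $\exp(c|\log\eps|^2/\log|\log\eps|)$ suggested by Bourgain, and an example shows that this time is optimal in the abstract setting.
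\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Near an elliptic equilibrium, and in a basis of normal modes, many semilinear Hamiltonian PDEs on compact manifolds read
\begin{equation}\label{eq:pde}
\ic\partial_t u_j=\omega_ju_j+(\nabla G(u))_j,\qquad j\in\mathbb N=\{1,2,\dots\},
\end{equation}
where $\omega_j>0$ and $G$ vanishes to third order at the origin. Solutions do not decay, and in high dimension the energy does not control the nonlinearity. One therefore wants to know how long a smooth solution of size $\eps\ll1$ survives.

The answer depends on the small divisors $\pm\omega_{j_1}\pm\dots\pm\omega_{j_q}$. If they are bounded below by a negative power of the \emph{third largest} frequency involved, Birkhoff normal forms give stability for times $\eps^{-r}$, with $r$ arbitrary \cite{Bam03,BG06,BDGS07}. For the Klein--Gordon equation this strong condition is known only in special geometries, such as Zoll manifolds. On a general manifold one has, for almost every mass, the weak condition in which the \emph{largest} frequency appears \cite{DS04,DI17}. Bernier, Faou and Gr\'ebert \cite{BFG20} on tori, and then Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI25} on all compact boundaryless manifolds, showed that the weak condition still yields existence for times $\eps^{-r}$. Sun, Li and Dong \cite{SLD26} extended this to Dirichlet problems.

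These theorems say that the lifespan of smooth solutions beats every power of $\eps^{-1}$, but they give no rate. Explicit rates, the analogue for PDEs of Nekhoroshev's theorem, have been obtained on tori, for equations whose frequencies have a special structure (see e.g. \cite{FG13,BMP20,FM23,YL26b}). They take the form $\exp(|\log\eps|^{\beta})$ with $\beta>1$. Bourgain \cite{Bou04} suggested that the best possible time is
\begin{equation}\label{eq:bourgain}
\exp\big(c|\log\eps|^2/\log|\log\eps|\big),
\end{equation}
a scale which also occurs in \cite{BFG88,BG25}. With the mass as the only parameter, Feola and Massetti \cite{FM26} reach $\beta=10/9$ for Klein--Gordon on the circle, and Yu and Li \cite{YL26a} reach $7/6$, up to a logarithm, for sublinear dispersion laws on tori. To our knowledge, nothing of this kind was available under the weak condition alone. We prove the following.

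\begin{result}
Assume a quantitative form of the weak non-resonance condition.
\begin{enumerate}
\item Every Gevrey datum of size $\eps$ gives a solution which remains of size $\eps$ in Sobolev norm up to times $\exp(|\log\eps|^\beta)$, for some $\beta>1$.
\item Arbitrarily close to any direction there is an open set of data of size $\eps$ for which the same holds up to times $\exp(c\eps^{-\kappa})$.
\end{enumerate}
\end{result}

Theorems \ref{thm:A} and \ref{thm:B} are the precise statements. For Klein--Gordon equations every $\beta<3/2$ is allowed, whatever the dimension and the geodesic flow (Theorem \ref{thm:kg}). The same holds near ground states of Schr\"odinger equations (Theorem \ref{thm:gs}), and with a spectral multiplier we obtain \eqref{eq:bourgain} (Theorem \ref{thm:mult}). Theorem \ref{thm:C} shows that, in the abstract setting, the exponential time in (2) cannot be extended to all Gevrey data.

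The results have three limitations. The nonlinearity must be analytic in the unknown. We control Sobolev norms of the solution, not its Gevrey norm. Finally, when the mass is the only parameter, we do not know whether $3/2$ can be raised to $2$.

\subsection*{Basic notations}
We put $L=|\log\eps|$. The letters $c,C$ and the symbols $\lesssim,\sim$ refer to positive constants depending only on the fixed data: the equation, the function spaces and the Sobolev index. They never depend on $\eps$, nor, unless we say so, on the parameters $r,K$ of the normal form.

\section{Abstract theorems}

Let $\omega\in(0,\infty)^{\mathbb N}$ and $\Omega u=(\omega_ju_j)_j$. We use the spaces
$$
h^s=\Big\{u\in\mathbb C^{\mathbb N}\ \Big|\ \|u\|_s^2:=\sum_j\omega_j^{2s}|u_j|^2<\infty\Big\},
$$
and take gradients for the real scalar product $(u,v)=\Re\sum u_j\overline{v_j}$. The complexification of $h^s$ is $\hh^s=h^s\times h^s$, with $\|u\|_s^2=\frac12(\|u^+\|_s^2+\|u^-\|_s^2)$. Its \emph{real points} $(u,\bar u)$ are identified with $u\in h^s$. The vector field of a holomorphic function $F$ is $X_F=(-2\ic\partial_{u^-}F,2\ic\partial_{u^+}F)$. Thus \eqref{eq:pde} is the restriction to real points of
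$$
\partial_tu=X(u):=Au+X_G(u),\qquad Au=(-\ic\Omega u^+,\ic\Omega u^-).
$$
We fix an integer $s\ge1$ and a real $a\ge1$, and consider three assumptions.

\begin{itemize}
\item[(H1)] \emph{Analyticity.} The real function $G$ is analytic and of order at least $3$ at the origin of $h^{s-1}$. For $\varsigma=s-1$ and $\varsigma=s$, $\nabla G$ is real analytic from a neighborhood of $0$ in $h^\varsigma$ into $h^\varsigma$.

\item[(H2)] \emph{Weak non-resonance.} There are $\tau>0$ and a partition of $\mathbb N$ into finite, possibly empty, clusters $\mathcal C_k$, $k\geq1$, with $\omega_j\sim2^k$ on $\mathcal C_k$, such that the following holds. If $\ell\in\mathbb Z^{\mathbb N}$ has finite support and $\sum_{j\in\mathcal C_k}\ell_j\ne0$ for some $k$, then
$$
|\ell\cdot\omega|\ge\Big(2+|\ell|_1+\max_{\ell_j\neq0}\omega_j\Big)^{-\tau p^a},\qquad p=\#\operatorname{supp}\ell .
$$

\item[(H3)] \emph{Gevrey scale.} There are complex Banach spaces $(\mathcal G_\lambda)_{1\le\lambda\le2}$, continuously embedded in $\hh^{s+1}$, whose norms increase with $\lambda$, and constants $b,C_*\ge1$, such that
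$$
\|X(u)\|_{\mathcal G_{\lambda'}}\le C_*(\lambda-\lambda')^{-b}\|u\|_{\mathcal G_\lambda}
\quad\text{if }\lambda'<\lambda\text{ and }\|u\|_{\mathcal G_\lambda}\le C_*^{-1}.
$$
\end{itemize}

By a solution we mean a solution in $C^0(I;h^{s+1})\cap C^1(I;h^s)$. By (H1) and standard semigroup theory, a datum in $h^{s+1}$ which is small in $h^s$ has a unique solution, and this solution continues as long as it stays small in $h^s$.

\begin{theorem}\label{thm:A}
Assume {\rm(H1)--(H3)}. For $\eps$ small enough and any real datum with $\|u_0\|_{\mathcal G_2}\le\eps$, the solution of \eqref{eq:pde} exists and satisfies $\|u(t)\|_s\le C\eps$ for
$$
|t|\le\exp\Big(c\,\frac{L^{1+1/a}}{(\log L)^{1/a}}\Big).
$$
\end{theorem}

Let $E_K$ be the space of sequences supported in $\mathcal C_1\cup\dots\cup\mathcal C_K$, and let $n_K$ be its complex dimension.

\begin{theorem}\label{thm:B}
Assume {\rm(H1)} and {\rm(H2)}, and fix $K\ge1$. There are $\kappa,\eps_K>0$ such that, for $\eps\le\eps_K$, there is an analytic map $\Phi_\eps:\{z\in E_K\mid\|z\|_s\le\eps\}\to h^{s+1}$ with the following properties.
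\begin{itemize}
\item $\|\Phi_\eps(z)-z\|_s\le\eps^{3/2}$.
\item If $\|u_0-\Phi_\eps(z)\|_{s+1}\le\exp(-\eps^{-\kappa})$ for some $z$, the solution exists and satisfies $\|u(t)\|_s\le C\eps$ for $|t|\le\exp(c\eps^{-\kappa})$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:C}
Let $s\ge2$. There is a system satisfying {\rm(H1)--(H3)} with $a=1$ which has, for arbitrarily small $\eps$, a solution with $\|u(0)\|_{\mathcal G_2}\le\eps$ and $\|u(t)\|_s=1/4$ at some time $0<t\le\exp(CL^2/\log L)$.
\end{theorem}

So Theorem \ref{thm:A} is optimal for $a=1$, up to the value of $c$. The example, given in Appendix \ref{app:B}, has a nonlocal nonlinearity.

Let us describe the proof and its debts to earlier work.
\begin{itemize}
\item The basic mechanism comes from \cite{BFG20,BBGI25}. After a normal form the $\ell^2$ norm of the high modes is almost conserved. A higher norm grows only polynomially, and one interpolates between the two.

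\item In \cite{BBGI25}, multilinear estimates and a Sobolev norm whose index grows with the order of the normal form are propagated through the changes of variables. Here the normal form takes place in a single space, with a radius that is polynomial in its order and in the smallest divisor. The estimates at other regularities follow from the symmetry of Hessians.

\item Since the change of variables is only controlled on $h^s$, it is not clear that it maps a Gevrey datum to one with tiny high modes. We deduce this from the transformed equation, read as an elliptic relation between holomorphic functions on nested Gevrey balls. This is what lets us cut at a frequency polynomial in $L$.

\item The idea of replacing spatial regularity by time derivatives, and that of solving cohomological equations by averaging in fixed spaces, are used for polynomial times in \cite{SLD26}. Lemma \ref{lem:growth} is a modified energy argument in the spirit of \cite{PTV17}. Exponential times near finite dimensional sets go back, on special domains, to \cite{Bam99}; see also the approximate solutions of \cite{Bou96}.
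\end{itemize}

\section{Applications}

Let $\mathcal M$ be a smooth compact connected Riemannian manifold without boundary, of dimension $d\geq1$. For $\sigma\ge1$ and $R>0$ we define, with the Levi-Civita connection,
$$
\|\psi\|_{\sigma,R}=\sum_{k\ge0}\frac{R^k}{(k!)^\sigma}\|\nabla^k\psi\|_{L^\infty}.
$$
If the metric is Gevrey of order $\sigma$ (analytic when $\sigma=1$), every function of that class has a finite norm for some $R$. The proofs use only the norm itself. The regularity of the metric is what guarantees a large supply of data.

\subsection{Nonlinear Klein--Gordon equations}
Consider, for real valued $\Psi$,
\begin{equation}\label{eq:KG}\tag{KG}
\partial_t^2\Psi=\Delta\Psi-(V+m)\Psi+f(x,\Psi),\qquad f(x,\Psi)=\sum_{q\ge2}f_q(x)\Psi^q .
\end{equation}
Here $V\ge0$ is smooth, the $f_q$ are real, and $\|f_q\|_{H^k}\le C_k^q$ for all $k,q$. We write $\mathcal X^s=H^{s+1/2}\times H^{s-1/2}$.

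\begin{theorem}\label{thm:kg}
For almost every $m>0$ and every integer $s>(d+1)/2$, the following holds.
\begin{enumerate}
\item Suppose that $\|V\|_{\sigma,R}<\infty$ and $\|f_q\|_{\sigma,R}\le C^q$. If $\eps$ is small enough and $\|\Psi(0)\|_{\sigma,R}+\|\partial_t\Psi(0)\|_{\sigma,R}\le\eps$, then the solution of \eqref{eq:KG} exists, with $\|(\Psi,\partial_t\Psi)(t)\|_{\mathcal X^s}\lesssim\eps$, for
\begin{equation}\label{eq:T32}
|t|\le\exp\big(cL^{3/2}/\sqrt{\log L}\big).
\end{equation}
\item Make no Gevrey assumption, and fix $v\in\mathcal X^s$ and $\eta>0$. There is $\kappa>0$ such that, for all small $\eps$, the same conclusion holds for $|t|\le\exp(c\eps^{-\kappa})$ and all data in a ball of $\mathcal X^{s+1}$ of radius $\exp(-\eps^{-\kappa})$, whose center lies within $\eta\eps$ of $\eps v$ in $\mathcal X^s$.
\end{enumerate}
\end{theorem}

\subsection{Ground states of nonlinear Schr\"odinger equations}
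Normalize the volume measure of $\mathcal M$ to have mass one, let $f$ be real analytic, and consider
\begin{equation}\label{eq:NLS}\tag{NLS}
\ic\partial_tz=-\Delta z+f(|z|^2)z .
\end{equation}
Let $\mu_1$ be the first positive eigenvalue of $-\Delta$.

\begin{theorem}\label{thm:gs}
There is a null set $\mathcal N\subset\mathbb R$ with the following property. Let $p_0>0$ satisfy $2p_0f'(p_0)\in(-\mu_1,\infty)\setminus\mathcal N$, and let $k\geq0$. If $\eps$ is small enough, $\|z_0\|_{L^2}^2=p_0$ and $\|z_0-\int z_0\|_{\sigma,R}\le\eps$, then the solution of \eqref{eq:NLS} exists for the times \eqref{eq:T32} and satisfies
$$
\inf_{\theta\in\mathbb R}\|z(t)-\sqrt{p_0}e^{\ic\theta}\|_{H^k}\lesssim\eps .
$$
\end{theorem}

\subsection{Nonlinear Schr\"odinger equations with a spectral multiplier}
Let $(e_j)$ be a real orthonormal eigenbasis of $-\Delta$, with nondecreasing eigenvalues. Fix $n_0\ge0$ and define $\Xi e_j=\xi_je_j$, where the $\xi_j$ are independent and uniform in $[0,j^{-n_0}]$. Let $f$ be real analytic with $f(0)=0$.

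\begin{theorem}\label{thm:mult}
Suppose that $\mathcal M$ and its metric are analytic. Almost surely, for all $R>0$ and $k\ge0$, if $\eps$ is small enough and $\|e^{R\sqrt{-\Delta}}z_0\|_{L^2}\le\eps$, then the solution of
$$
\ic\partial_tz=-\Delta z+\Xi z+f(|z|^2)z
$$
exists and satisfies $\|z(t)\|_{H^k}\lesssim\eps$ for $|t|\le\exp(cL^2/\log L)$.
\end{theorem}

\section{Proofs of the applications}

The Leibniz rule shows that $\|\cdot\|_{\sigma,R}$ is an algebra norm. Since $\nabla^k\Delta\psi$ is a contraction of $\nabla^{k+2}\psi$, we also have, for $R/2\le R_1<R_2\le R$,
\begin{equation}\label{eq:Delta}
\|\Delta\psi\|_{\sigma,R_1}\lesssim\sup_k\Big[(k+2)^{2\sigma}\Big(\frac{R_1}{R_2}\Big)^k\Big]\|\psi\|_{\sigma,R_2}\lesssim\frac{\|\psi\|_{\sigma,R_2}}{(R_2-R_1)^{2\sigma}} .
\end{equation}

\subsection{Klein--Gordon}\

\noindent\underline{\emph{Step 1: Complex coordinates.}}
Let $\Omega=\sqrt{-\Delta+V+m}$, and identify functions with their coefficients in a real eigenbasis. The variable $u=\Omega^{1/2}\Psi+\ic\Omega^{-1/2}\partial_t\Psi$ identifies $\mathcal X^s$ with $h^s$. It solves \eqref{eq:pde} with
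$$
G(u)=-\int_{\mathcal M}F(x,\Omega^{-1/2}\Re u)\,\dd x,\qquad F(x,\Psi)=\int_0^\Psi f(x,y)\,\dd y .
$$

\noindent\underline{\emph{Step 2: The assumptions.}}
The spaces $H^{s\pm1/2}$ are algebras, which gives (H1). Proposition \ref{prop:dioph} gives (H2) with $a=2$ for almost every $m$. Part (2) follows from Theorem \ref{thm:B}, applied with a large multiple of $\eps$, once $v$ is approximated within $\eta/2$ by an element of some $E_K$.

For part (1), let $\mathcal G_\lambda$ consist of the points $u^\pm=\Omega^{1/2}\Psi_0\pm\ic\Omega^{-1/2}\Psi_1$, with complex valued $\Psi_0,\Psi_1$, normed by $\|\Psi_0\|_{\sigma,\lambda R/2}+\|\Psi_1\|_{\sigma,\lambda R/2}$. In these variables
$$
X=(\Psi_1,\ \Delta\Psi_0-(V+m)\Psi_0+f(x,\Psi_0)).
$$
The algebra property and \eqref{eq:Delta} give (H3) with $b=2\sigma$, and Theorem \ref{thm:A} applies. \qed

\subsection{Ground states}\

\noindent\underline{\emph{Step 1: Reduction.}}
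Following \cite{FGL13}, write $z=e^{-\ic\theta}Z$ with $Z=\alpha+w$, where $\int w=0$ and $\alpha=(p_0-\|w\|_{L^2}^2)^{1/2}$. Put $g=f(|Z|^2)Z$. Then \eqref{eq:NLS} is equivalent to $\partial_t\theta=\alpha^{-1}\Re\int g$ together with
\begin{equation}\label{eq:w}
\ic\partial_tw=-\Delta w+g-\int g-\Big(\alpha^{-1}\Re\int g\Big)w .
\end{equation}
The right-hand side is the gradient of $\frac12\int(|\nabla w|^2+F(|Z|^2))$, where $F'=f$. Let $\mu_j$ be the positive eigenvalues of $-\Delta$, let $w_j$ be the coefficients of $w$ in a real eigenbasis, and put $m=2p_0f'(p_0)$. Since $\int|Z|^2=p_0$, this Hamiltonian has no linear part, and its quadratic part is
$$
\frac12\sum_j\big((\mu_j+m)(\Re w_j)^2+\mu_j(\Im w_j)^2\big).
$$
Set $u_j=\nu_j\Re w_j+\ic\nu_j^{-1}\Im w_j$ with $\nu_j=(1+m/\mu_j)^{1/4}$. This map is symplectic and is an isomorphism of every Sobolev space. It leads to \eqref{eq:pde} with $\omega_j=\sqrt{\mu_j(\mu_j+m)}$.

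\noindent\underline{\emph{Step 2: The assumptions.}}
Here $h^s$ is the mean-zero subspace of $H^{2s}$, so (H1) holds for large $s$. Proposition \ref{prop:dioph} gives (H2) with $a=2$ for almost every $m>-\mu_1$. Let $\mathcal G_\lambda$ consist of the mean-zero pairs $(w^+,w^-)$, normed by $\|w^+\|_{\sigma,\lambda R/2}+\|w^-\|_{\sigma,\lambda R/2}$. Apart from $\Delta w$, the complexification of \eqref{eq:w} is built from products, integrals and convergent power series, and it vanishes at $0$. Hence (H3) holds, and Theorem \ref{thm:A} with $2s\ge k$ concludes. \qed

\subsection{Spectral multipliers}\label{sub:mult}
The function $u=e^{-\ic t}z$ solves \eqref{eq:pde} with $\omega_j=1+\mu_j+\xi_j$, where $\mu_j$ now runs over all the eigenvalues of $-\Delta$. Again (H1) holds for large $s$.

By the Weyl law, for integers $N\ge2$ and $p\geq1$, at most $N^{Cp}$ vectors $\ell$ have $p$ nonzero entries, satisfy $|\ell|_1\le N$, and are supported where $\mu_j\le N$. For each of them, varying a single $\xi_j$ shows that $|\ell\cdot\omega|\le N^{-\tau p}$ has probability at most $N^{C-\tau p}$. The sum of these probabilities tends to $0$ as $\tau\to\infty$. So (H2) holds almost surely, with $a=1$ and dyadic clusters.

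For (H3) we use a theorem of Boutet de Monvel \cite{BdM78,Ste14}. There is $R_0>0$ such that, for $0<R'<R_0$ and all $k$, analytic continuation is an isomorphism from $e^{-R'\sqrt{-\Delta}}H^k(\mathcal M)$ onto the space of holomorphic functions on the Grauert tube $\mathcal M_{R'}$ with boundary values in $H^{k+(d-1)/4}(\partial\mathcal M_{R'})$. For $k=d$ the latter space is an algebra.

Fix $R_1>0$ with $2R_1<\min(R,R_0)$, and let $\mathcal G_\lambda=(e^{-\lambda R_1\sqrt{-\Delta}}H^d)^2$. The algebra estimate holds for $\lambda=1$ and $\lambda=2$, hence uniformly in between by bilinear complex interpolation. The operator $A$ is diagonal and loses a factor $C(\lambda-\lambda')^{-2}$. This proves (H3), and Theorem \ref{thm:A} applies. \qed

\section{Functional setting}

From here on we assume (H1) and (H2).

\subsection{Hamiltonians and flows}

\begin{definition}
Let $B_\rho$ be the open ball of radius $\rho$ in $\hh^s$. We denote by $\mathscr H_\rho$ the space of holomorphic functions $F$ on $B_\rho$, real at real points and of order at least $3$ at $0$, such that $X_F:B_\rho\to\hh^s$ is holomorphic and
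$$
|F|_\rho:=\sup_{B_\rho}\|X_F\|_s<\infty .
$$
\end{definition}

By (H1), $|G|_\rho\lesssim\rho^2$ for small $\rho$.

\begin{lemma}\label{lem:flow}
Let $0<\eta<\rho$ and $\chi,P\in\mathscr H_\rho$ with $|\chi|_\rho\le\eta/4$. For $|t|\le1$, the flow $\phi^t$ of $X_\chi$ is a holomorphic symplectic map from $B_{\rho-\eta}$ to $B_{\rho-\eta/2}$. It preserves real points and satisfies
$$
\|\phi^t(u)-u\|_s\le|\chi|_\rho,\qquad |P\circ\phi^t-P|_{\rho-\eta}\lesssim\eta^{-1}|\chi|_\rho|P|_\rho .
$$
\end{lemma}
\begin{proof}
Existence and the first bound follow from the Cauchy--Lipschitz theorem. On $B_{\rho-\eta/2}$, Cauchy's estimate gives $\|\dd X_\chi\|\le2|\chi|_\rho/\eta$ and $\|\dd X_P\|\le2|P|_\rho/\eta$. By Gr\"onwall's lemma, $\|(\dd\phi^t)^{-1}-\mathrm{Id}\|\lesssim|\chi|_\rho/\eta$. We conclude with the identity $X_{P\circ\phi^t}=(\dd\phi^t)^{-1}X_P\circ\phi^t$.
\end{proof}

\subsection{Estimates at other regularities}

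The next two lemmas take the place of multilinear estimates.

\begin{lemma}\label{lem:interp}
Let $\varsigma\ge0$, $|\varsigma'|\le\varsigma$, and let $T$ be a real linear operator on $h^\varsigma$ of norm at most $M$. Suppose that $T$ is symmetric, or that $T$ is symplectic with an inverse of norm at most $M$. Then $T$ has norm at most $M$ on $h^{\varsigma'}$.
\end{lemma}
\begin{proof}
We have $(Tu,v)=(u,Tv)$ in the first case and $(\ic Tu,v)=(\ic u,T^{-1}v)$ in the second. Duality gives the bound on $h^{-\varsigma}$, and interpolation gives the rest.
\end{proof}

\begin{lemma}\label{lem:growth}
If a solution satisfies $\|u(0)\|_{s+1}\le1$ and stays in a small enough ball of $h^s$ on $[0,T]$, then $\|\partial_tu(t)\|_{s-1/2}^2\lesssim1+t$ on $[0,T]$.
\end{lemma}
\begin{proof}
Put $k=s-1$ and $B(t)=\dd\nabla G(u(t))$. This operator is symmetric. By (H1) and Lemma \ref{lem:interp}, it is small on $h^\varsigma$ for $|\varsigma|\le s$. Since $\|\partial_tu\|_k\lesssim1$, it is also $C^1$ in time as an operator on $h^\varsigma$ for $|\varsigma|\le k$, with $\|\dot B\|\lesssim1$. In particular $\mathcal L=-\ic(\Omega+B)$ is an isomorphism from $h^{\varsigma+1}$ to $h^\varsigma$ for $0\le\varsigma\le s$, with uniform bounds.

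The function $w=\partial_tu\in C^0(h^s)\cap C^1(h^k)$ solves $\partial_tw=\mathcal Lw$. Hence $w_k=\mathcal L^kw\in C^0(h^1)\cap C^1(h^0)$ solves
$$
\partial_tw_k=\mathcal Lw_k+e,\qquad e=\sum_{0\le i<k}\mathcal L^i\dot{\mathcal L}\mathcal L^{k-1-i}w ,
$$
and $\|w_k\|_0+\|e\|_1\lesssim\|w\|_k\lesssim1$. The energy $E=((\Omega+B)w_k,w_k)$ is comparable to $\|w\|_{s-1/2}^2$. As $((\Omega+B)w_k,\mathcal Lw_k)=0$, we get
$$
\dot E=(\dot Bw_k,w_k)+2(w_k,(\Omega+B)e)=O(1).
$$
Since $E(0)\lesssim1$, the lemma follows.
\end{proof}

\section{Normal form}

Fix integers $K\ge1$ and $r\ge3$. A mode $j\in\mathcal C_k$ is \emph{high} if $k>K$, and \emph{low} otherwise. We write $\Pi$ for the projection on the high modes.

\subsection{Removable terms}

A holomorphic function is determined by its Taylor coefficients on the monomials $(u^+)^\alpha(u^-)^\beta$, because finitely supported sequences are dense. The \emph{type} of a monomial is the pair formed by its degrees in $\Pi u^+$ and in $\Pi u^-$.

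\begin{definition}
A monomial is \emph{removable} in either of the following cases:
\begin{itemize}
\item its type is $(1,0)$, $(0,1)$, $(2,0)$ or $(0,2)$;
\item its type is $(0,0)$ and $\sum_{j\in\mathcal C_k}(\alpha_j-\beta_j)\ne0$ for some $k$.
\end{itemize}
We denote by $\mathfrak p$ the projection on the removable monomials, and by $\mathfrak p_r$ the projection on those of degree at most $r$.
\end{definition}

\begin{lemma}\label{lem:proj}
The projection on any given type does not increase $|\cdot|_\rho$. Moreover $|\mathfrak pF|_\rho\le6|F|_\rho$ and $|\mathfrak p_rF|_\rho\le6r|F|_\rho$. Every removable monomial of degree at most $r$ satisfies
\begin{equation}\label{eq:gamma}
|(\alpha-\beta)\cdot\omega|\ge\gamma:=(C_0r2^K)^{-\tau\min(r,\,n_K+2)^a},
\end{equation}
where $C_0\geq1$ is a constant.
\end{lemma}
\begin{proof}
If $S$ multiplies each coordinate $u_j^\pm$ by a number of modulus one, then $|F\circ S|_\rho=|F|_\rho$. Each of the following projections is an average of such compositions against a character of a torus: the projection on a given type, on a given degree, and on the functions invariant under the rotation of each low cluster. This proves the first claims.

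Let $\ell=\alpha-\beta$. The entries of $\ell$ at high modes all have the same sign, so in every case some cluster sum of $\ell$ is nonzero. The support of $\ell$ has at most $\min(r,n_K+2)$ elements. The low modes contribute at most $Cr2^K$ to $|\ell\cdot\omega|$. If a high frequency of the monomial exceeds $Cr2^K+1$, then $|\ell\cdot\omega|\ge1$. Otherwise (H2) gives \eqref{eq:gamma}.
\end{proof}

\begin{lemma}\label{lem:coh}
Let $F=\mathfrak p_rF\in\mathscr H_\rho$. There is a polynomial $\chi\in\mathscr H_\rho$, with the same monomials as $F$, such that $|\chi|_\rho\lesssim\gamma^{-1}|F|_\rho$. Wherever it is defined in $B_\rho$, its flow preserves $\hh^{s+1}$ and satisfies, at points of $\hh^{s+1}$,
\begin{equation}\label{eq:pull}
(\dd\phi^1)^{-1}A\phi^1=A-\int_0^1X_{F\circ\phi^t}\,\dd t .
\end{equation}
\end{lemma}
\begin{proof}
Choose a real $\mathsf k\in L^1(\mathbb R)$ with $\int\mathsf k(t)e^{-\ic t\xi}\dd t=\ic/\xi$ for $|\xi|\ge1$. Such a kernel exists because a smooth odd extension of $1/\xi$ lies in $H^1(\mathbb R)$. Set
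$$
\chi=\int_{\mathbb R}\mathsf k(\gamma t)\,F\circ e^{tA}\,\dd t .
$$
The bound on $\chi$ holds since $|F\circ e^{tA}|_\rho=|F|_\rho$. Each monomial of $F$ gets multiplied by $\ic/((\alpha-\beta)\cdot\omega)$, so $\chi\circ e^{tA}-\chi=\int_0^tF\circ e^{\theta A}\dd\theta$. In terms of vector fields,
$$
e^{-tA}X_\chi(e^{tA}u)-X_\chi(u)=\int_0^te^{-\theta A}X_F(e^{\theta A}u)\,\dd\theta .
$$
Let $u\in\hh^{s+1}$. Dividing by $t$ and letting $t\to0$ shows that $X_\chi(u)\in\hh^{s+1}$ and
$$
AX_\chi(u)-\dd X_\chi(u)Au=-X_F(u).
$$
So $X_\chi$ is a continuous polynomial on $\hh^{s+1}$, and it grows at most linearly in that norm on $B_\rho$. Its flow therefore preserves $\hh^{s+1}$. The last identity also says that the $t$-derivative of $(\dd\phi^t)^{-1}A\phi^t$ is $-X_{F\circ\phi^t}$, which gives \eqref{eq:pull}.
\end{proof}

\subsection{The normal form theorem}

\begin{theorem}\label{thm:nf}
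Let $\rho=c_*\gamma r^{-3}$, where $c_*$ is a small enough constant. There are $P\in\mathscr H_{2\rho}$ and holomorphic symplectic maps $\Phi,\Theta:B_\rho\to B_{2\rho}$, preserving real points and $\hh^{s+1}$, such that:
\begin{itemize}
\item $\Phi$ and $\Theta$ move each point $u$ by at most $\|u\|_s^2/\rho$, and they are inverse to each other on $B_{\rho/2}$;
\item on $B_\rho\cap\hh^{s+1}$,
\begin{equation}\label{eq:conj}
\dd\Theta\,X=(A+X_P)\circ\Theta,\qquad \dd\Phi\,(A+X_P)=X\circ\Phi ;
\end{equation}
\item $|P|_{2\rho}\lesssim r\rho^2$ and $\mathfrak p_rP=0$.
\end{itemize}
\end{theorem}

\begin{proof}
\underline{\emph{$\triangleright$ Step 1: Iteration.}}
Let $\rho_i=(3-i/r)\rho$, $P_0=G$ and $M=|G|_{3\rho}\lesssim\rho^2$. For $0\le i\le r$ we construct $P_i\in\mathscr H_{\rho_i}$ such that $F_i=\mathfrak p_rP_i$ has order at least $i+3$ and
\begin{equation}\label{eq:ind}
|F_i|_{\rho_i}\le6r2^{-i}M,\qquad |P_i|_{\rho_i}\le M+2\sum_{j<i}|F_j|_{\rho_j}\le25rM .
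\end{equation}
This holds for $i=0$. Given $P_i$, let $\chi_i$ be associated with $F_i$ by Lemma \ref{lem:coh}, and let $\phi_i^t$ be its flow. We have $|\chi_i|_{\rho_i}\lesssim2^{-i}c_*\rho/r^2$, so Lemma \ref{lem:flow} applies with $\eta=\rho/r$. By \eqref{eq:pull}, the map $\phi_i^1$ pulls $A+X_{P_i}$ back to $A+X_{P_{i+1}}$, where
$$
P_{i+1}=P_i\circ\phi_i^1-\int_0^1F_i\circ\phi_i^t\,\dd t=:P_i-F_i+Q_i .
$$
The function $Q_i$ has order at least $i+4$. If $c_*$ is small,
$$
|Q_i|_{\rho_{i+1}}\le C\,\frac r\rho\,\frac{|F_i|_{\rho_i}}\gamma\,r\rho^2\le\frac{|F_i|_{\rho_i}}{12r}.
$$
Since $F_{i+1}=\mathfrak p_rQ_i$, this proves \eqref{eq:ind} at rank $i+1$.

\noindent\underline{\emph{$\triangleright$ Step 2: Conclusion.}}
The polynomial $F_r$ has degree at most $r$ and order at least $r+3$, so it vanishes. Take
$$
P=P_r,\qquad\Phi=\phi_0^1\circ\dots\circ\phi_{r-1}^1,\qquad\Theta=\phi_{r-1}^{-1}\circ\dots\circ\phi_0^{-1}.
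$$
The total displacement is at most $\sum|\chi_i|_{\rho_i}\le\rho$, so both maps are defined on $B_\rho$. They agree with the identity to first order at $0$, and the Schwarz lemma gives the quadratic bound.
\end{proof}

We split $P=P_{\rm low}+P_{1,1}+P_{\ge3}+\mathfrak pP$. Here $P_{\rm low}$ is the non-removable part of type $(0,0)$, $P_{1,1}$ is the part of type $(1,1)$, and $P_{\ge3}$ has order at least $3$ in the high modes.

\begin{proposition}\label{prop:est}
For $v\in B_\rho$ and $y=\Pi v$, we have $\Pi X_{P_{\rm low}}(v)=0$ and
\begin{equation}\label{eq:est1}
\|X_{P_{1,1}+P_{\ge3}}(v)\|_s\lesssim\|y\|_s,\qquad\|X_{\mathfrak pP}(v)\|_s\lesssim(\|v\|_s/\rho)^r .
\end{equation}
If $v$ is real, then $X_{P_{\rm low}}$ conserves each $J_k(v)=\sum_{j\in\mathcal C_k}|v_j|^2$, and
\begin{equation}\label{eq:est2}
(y,X_{P_{1,1}}(v))=0,\qquad\|X_{P_{\ge3}}(v)\|_0\lesssim r\|y\|_s\|y\|_0 .
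\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:proj}, each of the four pieces has norm $O(r\rho^2)$ in $\mathscr H_{2\rho}$, and $r\rho\le1$. The fields of $P_{1,1}$ and $P_{\ge3}$ vanish when $y=0$, and that of $\mathfrak pP$ vanishes to order $r$ at $0$. Cauchy's estimate and the Schwarz lemma then give \eqref{eq:est1}.

The function $P_{\rm low}$ does not depend on $y$ and is invariant under the rotation of each cluster. The function $P_{1,1}$ is invariant under $y\mapsto e^{\ic\theta}y$. This gives the algebraic claims.

Finally, put $z=v-y$. The Hessian of $P_{\ge3}$ vanishes at $z$. By Cauchy's estimate, its norm on $h^s$ at the point $z+ty$, $0\le t\le1$, is $O(r\|y\|_s)$. By Lemma \ref{lem:interp}, the same bound holds on $h^0$. Integrating in $t$ proves the last estimate.
\end{proof}

\section{Dynamical consequences: proof of Theorems \ref{thm:A} and \ref{thm:B}}

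\subsection{Confinement}

Both theorems rest on the following statement, whose constants are uniform in $K$ and $r$.

\begin{proposition}\label{prop:conf}
Let $\eps\le\rho^2$ be small enough. Let $u_0$ be real, with $\|u_0\|_s\le\eps$ and $\|u_0\|_{s+1}\le1$. Suppose that
$$
\|\Pi\Theta(u_0)\|_s+\eps^{r/4}\le\delta\le\eps^{16s+8}.
$$
Then the solution exists and satisfies $\|u(t)\|_s\lesssim\eps$ for $|t|\le T:=\delta^{-1/(16s+8)}$.
\end{proposition}

\begin{proof}
We treat positive times, the other case being identical. Note that $T\ge\eps^{-1}$ and $r\eps\le1$.

\noindent\underline{\emph{$\triangleright$ Step 1: Bootstrap assumptions.}}
Let $v=\Theta(u)$ and $y=\Pi v$. Given a large constant $C_1$, consider the largest subinterval of $[0,T]$ starting at $0$ on which the solution exists and
\begin{equation}\label{eq:boot}
\|u\|_s\le C_1\eps,\qquad\|y\|_0\le\delta^{1/2}.
\end{equation}
On this interval $\partial_tv=Av+X_P(v)$. For $\eps$ small in terms of $C_1$, the norms $\|u\|_s$ and $\|v\|_s$ differ by a factor at most $2$, and $\|v\|_s/\rho\le\eps^{1/4}$. Hence $\|X_{\mathfrak pP}(v)\|_s\lesssim\delta$.

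\noindent\underline{\emph{$\triangleright$ Step 2: The high modes in $h^s$.}}
The symplectic map $\dd\Theta(u)$ and its inverse $\dd\Phi(v)$ are uniformly bounded on $h^s$, by Cauchy's estimate. Lemmas \ref{lem:interp} and \ref{lem:growth} give $\|\partial_tv\|_{s-1/2}\lesssim T$. The equation for $v$ then gives $\|y\|_{s+1/2}\lesssim T$. By interpolation,
$$
\|y\|_s\le\|y\|_0^{\frac1{2s+1}}\|y\|_{s+1/2}^{\frac{2s}{2s+1}}\lesssim T^{-3},
\qquad\text{so}\qquad\int_0^t\|y\|_s\lesssim\eps^2 .
$$

\noindent\underline{\emph{$\triangleright$ Step 3: The high modes in $h^0$.}}
Proposition \ref{prop:est} gives
$$
\partial_t\|y\|_0^2\lesssim r\|y\|_s\|y\|_0^2+\delta\|y\|_0 .
$$
Since $r\eps^2\le1$, Gr\"onwall's lemma yields $\|y\|_0\lesssim T\delta$. For small $\eps$ this is less than $\delta^{1/2}/2$.

\noindent\underline{\emph{$\triangleright$ Step 4: The low modes.}}
Let $W=\sum_{k\le K}4^{ks}J_k(v)\sim\|v-y\|_s^2$. It is conserved by $A$ and by $X_{P_{\rm low}}$, so
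$$
\partial_tW\lesssim W^{1/2}(\|y\|_s+\delta).
$$
Thus $W^{1/2}\lesssim\eps+\eps^2+T\delta\lesssim\eps$. Together with Step 2, this gives $\|u\|_s\le C\eps$ with $C$ independent of $C_1$. For $C_1=2C$ both bounds in \eqref{eq:boot} are strictly improved, so the interval is all of $[0,T]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
After multiplying the norms of the spaces $\mathcal G_\lambda$ by a constant, we may assume that they dominate $\|\cdot\|_s$ and $\|\cdot\|_{s+1}$.

\noindent\underline{\emph{$\triangleright$ Step 1: Parameters.}}
Let
$$
r=\big\lfloor c_1(L/\log L)^{1/a}\big\rfloor,\qquad n=\lceil L^2\rceil,
$$
and let $K$ be the least integer with $2^K\ge L^{2b+3}$. If $c_1$ is small, then $r\le L$, and \eqref{eq:gamma} gives $\gamma\ge L^{-Cr^a}\ge\eps^{1/4}$. So $\rho^2\ge\eps$ for small $\eps$.

\noindent\underline{\emph{$\triangleright$ Step 2: The high modes of the transformed datum.}}
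Let $Y=\Pi\Theta$. For $0\le i\le n$ define the complex balls
$$
D_i=\big\{u\ \big|\ \|u\|_{\mathcal G_{1+i/n}}\le(2-i/n)\eps\big\}\subset B_\rho\cap\hh^{s+1},
$$
and put $M_i=\sup_{D_i}\|Y\|_s$. Let $u\in D_{i+1}$. By (H3), $u+\zeta X(u)\in D_i$ for all complex $\zeta$ with $|\zeta|\le(2C_*n^{b+1})^{-1}$. Cauchy's estimate in $\zeta$ gives
$$
\|\dd Y(u)X(u)\|_s\le2C_*n^{b+1}M_i .
$$
On the other hand, \eqref{eq:conj} reads $AY(u)=\dd Y(u)X(u)-\Pi X_P(\Theta(u))$. The high frequencies are at least $c2^K$, so \eqref{eq:est1} implies
$$
c2^K\|Y(u)\|_s\le2C_*n^{b+1}M_i+C\|Y(u)\|_s+C\eps^{r/4}.
$$
Since $2^K/n^{b+1}\to\infty$ as $\eps\to0$, we obtain $M_{i+1}\le e^{-1}M_i+\eps^{r/4}$. As $M_0\le1$ and $e^{-n}\le\eps^r$, it follows that $M_n\le3\eps^{r/4}$.

\noindent\underline{\emph{$\triangleright$ Step 3: Conclusion.}}
We have $u_0\in D_n$, so Proposition \ref{prop:conf} applies with $\delta=4\eps^{r/4}$. It gives $\log T\gtrsim rL$, which is the stated time. \qed

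\subsection{Proof of Theorem \ref{thm:B}}
Now $K$ is fixed. Let
$$
\kappa=\frac1{4(\tau(n_K+2)^a+3)},\qquad r=\lfloor\eps^{-\kappa}\rfloor .
$$
By \eqref{eq:gamma}, $\rho\ge c_K\eps^{1/4}$ for some $c_K>0$, so $2\eps\le\rho^2$ for small $\eps$. Let $\Phi_\eps$ be the restriction of $\Phi$. Then $\|\Phi(z)-z\|_s\le\eps^2/\rho\le\eps^{3/2}$. The second identity in \eqref{eq:conj} shows that $\Phi_\eps$ is analytic into $h^{s+1}$, with $\|\Phi(z)\|_{s+1}\lesssim2^K\eps+r\eps^2$.

A datum as in the statement therefore satisfies $\|u_0\|_s\le2\eps$ and $\|u_0\|_{s+1}\le1$. Since $\Pi\Theta(\Phi(z))=\Pi z=0$, it also satisfies $\|\Pi\Theta(u_0)\|_s\lesssim\exp(-\eps^{-\kappa})$. Proposition \ref{prop:conf} applies with $2\eps$ in place of $\eps$ and $\delta=C\exp(-\eps^{-\kappa})$. \qed

\appendix

\section{Small divisors}

The following estimate makes explicit the dependence on the number of modes in the non-resonance results of \cite{DS04,DI17}. The usual Vandermonde determinant is replaced by polynomial interpolation across a single spectral gap.

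\begin{proposition}\label{prop:dioph}
Let $0\le\mu_1\le\mu_2\le\dots$ satisfy $\#\{j\mid\mu_j\le x\}\lesssim x^{d/2}$ for $x\ge1$. Consider either of the families
\begin{enumerate}
\item $\omega_j=\sqrt{\mu_j+m}$, with $m>0$;
\item $\omega_j=\sqrt{\mu_j(\mu_j+m)}$, with $\mu_1>0$ and $m>-\mu_1$.
\end{enumerate}
Then {\rm(H2)} holds with $a=2$ for almost every $m$.
\end{proposition}

\begin{proof}
We restrict $m$ to a compact interval $I$.

\noindent\underline{\emph{$\triangleright$ Step 1: Clusters.}}
Let $\Lambda=4$ in case (1) and $\Lambda=2$ in case (2). By the pigeonhole principle, there is $\theta_k\in[\Lambda^k,\frac32\Lambda^k]$ at distance $\gtrsim\theta_k^{-d}$ from all the $\mu_j$. Put $\theta_0=-1$ and $\mathcal C_k=\{j\mid\theta_{k-1}<\mu_j<\theta_k\}$. Then $\omega_j\sim2^k$ on $\mathcal C_k$.

Let $\ell$ be as in (H2), with $p$ nonzero entries. Let $N\ge2$ be the least integer bounding $|\ell|_1$ and the $\mu_j$ on the support of $\ell$. There is $k\ge0$ such that $S=\sum_{\mu_j>\theta_k}\ell_j$ is a nonzero integer. Necessarily $\theta_k\le N$ and $p\le N$.

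\noindent\underline{\emph{$\triangleright$ Step 2: One derivative is large.}}
Let $g(m)=\ell\cdot\omega(m)$ and $x_j=(\mu_j+m)^{-1}$. Then
$$
g^{(i)}(m)=c_i\sum_j\ell_j\omega_jx_j^i,\qquad\tfrac14\le|c_i|\le i!\,.
$$
Moreover $1/\omega_j=\psi(x_j)$, where $\psi(x)=\sqrt x$ in case (1) and $\psi(x)=x/\sqrt{1-mx}$ in case (2).

Call \emph{nodes} the $x_j$ with $\ell_j\neq0$, and let $J$ be the convex hull of the nodes with $\mu_j>\theta_k$. Take $\eta=N^{-C}$ with $C$ large. The other nodes are then at distance at least $2\eta$ from $J$, and $\psi$ is holomorphic and $O(1)$ on the $2\eta$-neighborhood of $J$. Let $\Gamma$ be the boundary of the $\eta$-neighborhood of $J$, and set
$$
D(x)=\prod_{\ell_j\ne0}(x-x_j),\qquad
Q(x)=\frac1{2\pi\ic}\oint_\Gamma\frac{\psi(\zeta)}{D(\zeta)}\,\frac{D(\zeta)-D(x)}{\zeta-x}\,\dd\zeta .
$$
The polynomial $Q$ has degree less than $p$. Since $|D|\ge\eta^p$ on $\Gamma$, its coefficients satisfy $|Q_i|\le N^{Cp}$. By Cauchy's formula, at a node the product $\omega_jQ(x_j)$ equals $1$ if $\mu_j>\theta_k$ and $0$ otherwise. Therefore
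$$
\sum_{i<p}Q_i\,c_i^{-1}g^{(i)}(m)=S,\qquad|S|\ge1 .
$$
With $\beta=N^{-Cp}$ and $C$ large, we obtain for all $m\in I$
$$
\max_{i<p}|g^{(i)}(m)|\ge\beta,\qquad\max_{i\le p}|g^{(i)}(m)|\le\beta^{-1}.
$$

\noindent\underline{\emph{$\triangleright$ Step 3: Measure estimate.}}
Cut $I$ into $O(\beta^{-2})$ intervals, on each of which $|g^{(i)}|\ge\beta/2$ for some $i<p$. Let $\delta<\beta/2$, and let $E$ be the part of one such interval where $|g|\le\delta$. If $i=0$, then $E$ is empty. If $i\ge1$ and $|E|>0$, choose $m_0,\dots,m_i\in E$ with $|m_l-m_{l'}|\ge|l-l'|\,|E|/i$. The divided difference of $g$ at these points gives $\beta/2\le\delta(2i/|E|)^i$. Summing over the intervals,
$$
|\{m\in I\mid|g(m)|\le\delta\}|\le N^{Cp}\delta^{1/p}.
$$
There are at most $N^{Cp}$ vectors $\ell$ with given $N$ and $p$. With $\delta=N^{-\tau p^2}$, the total excluded measure is at most $\sum_{N\ge2,\,p\ge1}N^{(C-\tau)p}$, which tends to $0$ as $\tau\to\infty$. Since $\mu_j\lesssim\omega_j^2$, this proves (H2) after enlarging $\tau$.
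\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{app:B}

Take $\omega_j=j+\xi_j$, with $\xi_j$ independent and uniform in $[0,1]$. As in Subsection \ref{sub:mult}, (H2) holds almost surely with $a=1$. Set
$$
\|u\|_{\mathcal G_\lambda}^2=\sum_je^{\lambda j^{1/20}/4}(|u_j^+|^2+|u_j^-|^2),
$$
so that $A$ satisfies the bound in (H3) with $b=20$. For a large integer $L$, put
$$
\eps=e^{-L},\quad\alpha=\eps^2,\quad n=L^{20},\quad q=\lceil2L/\log L\rceil,\quad J=\lceil\eps^{-5}\rceil .
$$
The modes in $[2n,4n)$ will act as a pump, moving a small wave from the mode $4n$ to the mode $4n+J$.

\noindent\underline{\emph{$\triangleright$ Step 1: Combinations of pump frequencies are dense.}}
We claim that almost surely, for all large $L$, each $x\in[-3,3]$ lies within $\eps^5$ of some $\ell\cdot\omega$, with $\ell$ supported in $[2n,4n)$ and $|\ell|_1\le2q$.

Let $\nu$ be the empirical measure of the numbers $\pm(\omega_{2i+1}-\omega_{2i})$, $n\le i<2n$, and let $\nu_0$ be its expectation. The law $\nu_0$ is symmetric and compactly supported, has a bounded density, and satisfies $|\hat\nu_0(t)|\le4t^{-2}$. Apply Hoeffding's inequality on a grid of step $L^{-7}$, and then the Borel--Cantelli lemma. Almost surely, for large $L$, we get $|\hat\nu-\hat\nu_0|\le L^{-6}$ on $|t|\le\eps^{-6}$.

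Let $\varphi\ge0$ be a Schwartz function of integral one with $\operatorname{supp}\hat\varphi\subset[-1,1]$, and let $\varphi_\eps=\eps^{-6}\varphi(\eps^{-6}\,\cdot)$. Splitting the Fourier integral at $|t|=L^3$ gives
$$
\|(\nu^{*q}-\nu_0^{*q})*\varphi_\eps\|_{L^\infty}\lesssim qL^{-3}+\eps^{-6}L^{-5q}\lesssim L^{-2}.
$$
By the local central limit theorem, $\nu_0^{*q}*\varphi_\eps\gtrsim q^{-1/2}$ on $[-3,3]$. The same lower bound thus holds for $\nu^{*q}*\varphi_\eps$. But this function is $O(\eps)$ at distance at least $\eps^5$ from the support of $\nu^{*q}$, which proves the claim. We fix $\xi$ satisfying the claim and (H2).

\noindent\underline{\emph{$\triangleright$ Step 2: The Hamiltonian.}}
By Step 1, we can choose $\ell_0,\dots,\ell_{J-1}$ successively so that
$$
e_k:=\omega_{4n+k}-\omega_{4n}-(\ell_0+\dots+\ell_{k-1})\cdot\omega
$$
satisfies $|e_k|\le\eps^5$ for $0\le k\le J$. Write $y_k=u_{4n+k}$. Let $u^\ell$ be the monomial with factors $u_j^{\ell_j}$ where $\ell_j>0$ and $\bar u_j^{-\ell_j}$ where $\ell_j<0$. Define
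$$
G_L=|u_n|^2\Big(-\frac1{2\alpha^2}\sum_{k\le J}e_k|y_k|^2+\Re\sum_{k<J}b_k\,u^{\ell_k}y_k\bar y_{k+1}\Big),
$$
$$
b_k=\eps\,\alpha^{2q-|\ell_k|_1}J^{-1}\sqrt{(k+1)(J-k)} .
$$
All the coefficients are at most $\eps$. The weights defining $\hh^{s-1}$, $\hh^s$ and $\mathcal G_\lambda$ are nondecreasing and at least $1$, and consecutive weights have bounded ratios. On the ball of radius $1/2$ of any of these spaces, the $y$-component of $X_{G_L}$ is therefore $O(\eps)$. Each of the other $2n+1$ components is $O(q\eps\|y\|_0^2)$, and its weight is no larger than those of the $y_k$. So $\|X_{G_L}\|\le\eps^{1/2}$ on these balls.

Let $G=\sum_iG_{L_i}$, where $L_i$ grows so fast that the terms involve disjoint sets of modes. Then (H1) and (H3) hold, and each of these sets of modes spans an invariant subspace.

\noindent\underline{\emph{$\triangleright$ Step 3: The transfer.}}
For $L=L_i$, start from $u_j=\alpha$ for $j=n$ and for $2n\le j<4n$, from $y_0=J^{-3/2}$, and from zero in the other modes. This datum has norm at most $\eps$ in $\mathcal G_2$. We follow it under the finite dimensional system defined by $G_L$, which conserves $|u_n|$ and $\|y\|_0$.

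Multiply each pump mode $u_j$ by $e^{\ic\omega_jt}$, and each $y_k$ by $e^{\ic(\omega_{4n+k}-e_k)t}$. This removes the diagonal terms from their equations and leaves the monomials $u^{\ell_k}y_k\bar y_{k+1}$ unchanged. If the pump modes stayed equal to $\alpha$, we would have
$$
\ic\partial_ty=\beta J^{-1}Sy,\qquad\beta=\eps\alpha^{2q+2},
$$
where $S$ is the symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $\sqrt{(k+1)(J-k)}$. This matrix represents $x_1\partial_{x_2}+x_2\partial_{x_1}$ on homogeneous polynomials of degree $J$, in the basis of normalized monomials. At time $T=\pi J/(2\beta)$ the flow therefore sends the mode $y_0$ entirely to the mode $y_J$. This is the perfect state transfer of \cite{CDEL04}.

It remains to control the motion of the pump. Let $D$ be the largest value of $|u_j/\alpha-1|$ over the pump modes. As long as $D\le1/q$, we have $|\partial_tu_j|\lesssim q\beta\alpha^{-1}J^{-3}$. Hence $D\lesssim q\alpha^{-2}J^{-2}\ll1/q$ on all of $[0,T]$. The matrix in the equation for $y$ is thus perturbed by $O(\beta qD)$ in operator norm, and $T\beta qD\lesssim q^2\eps$. Duhamel's formula gives $|y_J(T)|\ge J^{-3/2}/2$, so $\|u(T)\|_s\ge J^{1/2}/2$.

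The norm $\|u\|_s$ therefore reaches $1/4$ before time $T\lesssim\eps^{-4q-10}\le\exp(CL^2/\log L)$. Up to that moment $u$ solves \eqref{eq:pde}. \qed

\end{document}
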